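\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zl}{\mathbb{Z}_{(\ell)}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\eps}{\varepsilon}

\title[Rational fibrations of smooth hypersurfaces]{On the rational fibrations\\of smooth hypersurfaces\\of odd dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

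\begin{abstract}
We show that a smooth complex hypersurface of odd dimension, whose degree is large compared with an integer $\kappa$, has no rational fibration with uniruled fibres of dimension at most $\kappa$; for $\kappa=2$, degree $8$ is enough. In positive characteristic we show that smooth cubics of odd dimension are not ruled, and that smooth hypersurfaces of odd dimension and higher degree are not birational to conic bundles, apart from four pairs of degree and characteristic which the method does not reach. The proofs rest on a congruence for the number of minimal rational curves, obtained from the $K$-theory of quasimaps at roots of unity.
\end{abstract}

\maketitle

\section*{Introduction}

In all that follows, $X\subset\PP^{n+1}$ is a smooth hypersurface of dimension $n\geq3$ and degree $d\geq3$ over an algebraically closed field $\Bbbk$ of characteristic $p\geq0$. We say that $X$ \emph{has no primitive cycles} if every algebraic cycle on $X$ is numerically equivalent to a rational multiple of a linear section. By the weak Lefschetz theorem this holds for every $X$ of odd dimension. In even dimension it holds for the geometric generic hypersurface \cite{deligne}. A \emph{conic bundle} is a morphism whose generic fibre is a smooth conic.

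If $n$ is large, $X$ contains a linear space of dimension $\kappa$, and the projection from it has uniruled fibres of dimension $\kappa$ as soon as $d\leq\kappa+2$. Our first result says that fibrations of this size disappear when the degree grows, however large $n$ may be.

\begin{thm}\label{thm:fib}
For every $\kappa\geq1$ there is an integer $d(\kappa)$ with the following property. If $\Bbbk=\CC$, $d\geq d(\kappa)$ and $X$ has no primitive cycles, then no dominant rational map $X\dashrightarrow Y$ has uniruled general fibres of dimension at most $\kappa$. One can take $d(2)=8$.
\end{thm}

\begin{thm}\label{thm:p}
Suppose that $p>0$ and that $X$ has no primitive cycles.\\
(i) If $d=3$ and $p\neq2$, then $X$ is not ruled; in particular it is not rational.\\
(ii) If $d\geq4$ and $(d,p)\neq(4,3),(5,3),(6,5)$, then $X$ is not birational to a conic bundle.
\end{thm}

Both theorems come from one congruence. Let $V\subset\PP^{n'}\times Y$ be a projective variety which is birational to $X$ and dominates $Y$, with $\dim Y>0$. Let $W$ be a normal projective variety with birational morphisms to $X$ and to $V$, and fix a point in an open set common to the three varieties. Suppose that its fibre in $V$ contains a rational curve through it, and let $D$ be the least degree of such a curve.

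The maps of degree $D$ from $\PP^1$ to the fibre which send $\infty$ to the point are given by vectors of polynomials with a fixed leading term. They form a cone in an affine space, where the coefficients of $t^{D-j}$ have weight $j$. We call \emph{minimal families} the components of this cone which have the largest dimension $\delta$. The \emph{multiplicity} of a minimal family is the value at $q=1$ of $(1-q)^\delta$ times the Hilbert series of its reduced closure. The family is \emph{free} if its generic member lifts to a free curve in the smooth locus of $W$. Its \emph{class} is then the element of $\operatorname{Hom}(\operatorname{Cl}W,\ZZ)$ defined by that curve.

\begin{prop}\label{prop:main}
Suppose that $X$ has no primitive cycles and that all the minimal families are free. Let $\ell<d$ be a prime with $\ell\nmid d$ and $\ell\neq p$. Then there is a minimal family whose class $\gamma_0$ has the following property: either $\gamma_0$ is divisible by $\ell$, or the sum $\mu$ of the multiplicities of the minimal families of class $\gamma_0$ lies in $\ell\Zl$.
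\end{prop}

The proof uses neither resolution of singularities nor weak factorization. The arcs on $X$ which lift to $W$ deform the hypergeometric series of $X$. We show that the deformation is a product of quantum dilogarithms, which forces a congruence between its values at $1$ and at an $\ell$-th root of unity. Then only one coefficient has to be computed geometrically.

Our method says nothing about hypersurfaces with primitive cycles. For cubics some assumption is necessary, since in every even dimension there are rational ones. We obtain no explicit value of $d(\kappa)$ for $\kappa\geq3$.

\section{Quasimaps}

Put $N=n+2$, let $f$ be an equation of $X$ and let $C\subset\mathbb{A}^N$ be the cone over $X$. A free curve on $W$ can exist only if $d<N$. Until the proofs of the two theorems we assume this inequality and the hypotheses of Proposition~\ref{prop:main}.

In this section a \emph{class} is an element of the Grothendieck group of equivariant coherent sheaves. We use homotopy invariance, Gysin and specialization maps \cite{chriss-ginzburg,qu} and the localization theorem \cite{thomason}. The \emph{$K$-polynomial} of a class supported in a linear representation is its image in the representation ring; the zero set of a coordinate of weight $a$ has $K$-polynomial $1-a$. We write $\Ll=\Oo_X(-1)$. By assumption, $K(X)_\QQ$ modulo numerical equivalence is $\QQ[\Ll]/(1-\Ll)^{n+1}$.

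For $L\geq0$ and $L'\leq L$, let $J(L,L')$ be the scheme of those $x=\sum_{0\leq j<L}x_jt^j$, $x_j\in\mathbb{A}^N$, for which $f(x)$ has no term of degree less than $L'$. We give $x_j$ the weight $w\sigma^j$. Put
$$\langle a\rangle_l=\prod_{j=1}^l(1-a\sigma^{-j}),$$
where for $l<0$ a product $\prod_{j=1}^l$ means $1/\prod_{j=l+1}^0$. For a class $\alpha$ on $J(L,L')$ with $K$-polynomial $K(w)$ we define
$$h_\beta(\alpha)=K(\Ll\sigma^{-\beta})\,\frac{\langle\Ll^d\rangle_{d\beta-L'}}{\langle\Ll\rangle_\beta^N}.$$

\begin{lemma}\label{lemma:span}
The function $K(w)\langle w^d\rangle_{-L'}$ is a linear combination, over $\QQ[w^{\pm1},\sigma^{\pm1}]$, of the functions $r_b=\langle w^d\rangle_{-db}/\langle w\rangle^N_{-b}$ with $b\geq0$.
\end{lemma}

\begin{proof}
This is clear for $L'\leq0$, and we use induction on $L'$. The closed set $x_0=0$ is $J(L-1,L'-d)$ with $w$ replaced by $w\sigma$. Since $r_1(w)r_b(w\sigma)=r_{b+1}(w)$, the claim holds for classes supported on it.

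Its complement is an affine bundle over $C\setminus\{0\}$. So it remains to consider the pull-back of a class on $C$, multiplied by the Koszul complex of the other $L'-1$ equations. Our function is then $K_0/(1-w^d)$, where $K_0$ is the $K$-polynomial of the class on $C$. Now $K_0$ lies in the ideal $(1-w)=(1-w^d,(1-w)^N)$, so the function is a combination of $r_0$ and $r_1$.
\end{proof}

Let $\Qq_\beta\subset\PP(H^0(\PP^1,\Oo(\beta))^N)$ be the scheme $f(x)=0$ of \emph{quasimaps} of degree $\beta$. The group $\Gm$ acts on it by rotating $\PP^1$, with fixed components $Xt^{\beta_1}$, $0\leq\beta_1\leq\beta$.

Let $\Gm$ also act with finitely many fixed points on a smooth projective variety $B$. Let $\Theta\subset\PP^1\times B$ be an invariant relative effective divisor, and let $c\geq0$. In the vector bundle $H^0(\Theta,\Oo(\beta))^N$ over $B$ consider the subscheme $J$ where $t^cf(x)=0$; here $t^c$ is the section of $\Oo(c)$ which vanishes only at $0$. Over a fixed point $b$ we have $\Theta=L_0\cdot0+L_\infty\cdot\infty$ and $J_b=J(L_0,L_0-c)\times J(L_\infty,L_\infty)$.

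\begin{lemma}\label{lemma:vir}
Let $\alpha$ be a class on $J$ which restricts to a product $\alpha_b\boxtimes\alpha'_b$ over each fixed point. There is a class $\alpha^{\rm vir}$ on $\Qq_\beta\times B$ whose localized contribution at $Xt^{\beta_1}\times\{b\}$ is numerically equivalent to
$$h_{\beta_1}(\alpha_b)\,h'_{\beta-\beta_1}(\alpha'_b)\big/\lambda_{-1}(T_b^*B),$$
where $h'$ is $h$ computed in the coordinate $1/t$. If $c=0$, the construction makes sense without the rotation action, and the Euler characteristics of $\alpha^{\rm vir}$ twisted by line bundles are constant in families.
\end{lemma}

\begin{proof}
Let $\Theta^+=\Theta+l\cdot0+l\cdot\infty$ and pull $\alpha$ back to the space of sections over $\Theta^+$. There $t^cf(x)$ is well defined on $\Theta^++c\cdot0$ and vanishes on $\Theta$, so it is a section of a bundle of rank $2l+c$. Multiplying by its Koszul complex, we get a class supported where $f(x)=0$ on $\Theta^+$, with the same $h$ and $h'$. So we may assume that $c=0$ and $L_0,L_\infty>d\beta$.

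Now $H^0(\PP^1,\Oo(\beta))^N$ is a subbundle of $H^0(\Theta,\Oo(\beta))^N$, and it meets $J$ in the cone over $\Qq_\beta\times B$. The normal cone of this intersection in $J$ lies in the kernel $\mathcal K$ of
$$df(x)\colon H^1(\Oo(\beta)(-\Theta))^N\longrightarrow H^1(\Oo(d\beta)(-\Theta)).$$
For $x\neq0$ the vector of polynomials $df(x)$ is nonzero, because $X$ is smooth. Hence the map is onto and $\mathcal K$ is a vector bundle. We define $\alpha^{\rm vir}$ by specializing $\alpha$ to the normal cone and restricting to the zero section of $\mathcal K$. These steps commute with base change, and for $c=0$ the two points added to $\Theta$ may be moved. This gives the last assertion. By localization on $B$, it also reduces the formula to the case where $B$ is a point.

Localize at $1-w\sigma^{\beta_1}$, and put $\Ll=w\sigma^{\beta_1}$. The subtorus $\Ll=1$ fixes a copy of $C$ in each factor of $J_b$, so $\alpha_b,\alpha_b'$ are direct images of classes $a,a'$ on $C$. The subscheme $C\times C$ meets our subbundle in the diagonal, and the normal cone is the fixed part of $\mathcal K$. So the contribution is $aa'$ times $\lambda_{-1}$ of the moving part of $\mathcal K^*$. The latter is the product of
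$$\prod_{\beta_1<j<L_0}(1-w\sigma^j)^N\Big/\prod_{d\beta_1<j<L_0}(1-w^d\sigma^j)$$
and of the analogous factor at $\infty$. As $X$ has no primitive cycles, $a$ is numerically a polynomial in $\Ll$. The $K$-polynomial of $\alpha_b$ is then $(1-\Ll^d)\,a\prod_{j<L_0,\,j\neq\beta_1}(1-w\sigma^j)^N$ modulo $(1-\Ll)^N$, and the formula follows.
\end{proof}

\section{Existing results}

Smooth cubic threefolds are irrational in every characteristic \cite{clemens-griffiths,murre,ciurca}. The very general complex cubic fourfold is irrational by \cite{kkpy}; that proof, like those in \cite{carazolli}, combines weak factorization with Iritani's blow-up formula for quantum cohomology \cite{iritani}. We know of no published result on the irrationality of cubics of dimension at least five over algebraically closed fields of positive characteristic. Stable birational invariants cannot give Theorem~\ref{thm:p}(i), because smooth stably rational cubics exist over $\QQ$ in every dimension $n\geq3$ \cite{tschinkel-zhang}.

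Fibrations with uniruled fibres are excluded for every smooth complex hypersurface with $d=n+1$ \cite{iskovskikh-manin,defernex}. For general ones with $d=n$ large, the rationally connected fibrations are classified in \cite{pukhlikov}. Koll\'ar \cite{kollar} proved that a very general complex hypersurface with $d\geq3\lceil(n+3)/4\rceil$ is not birational to a conic bundle, and Fiammengo \cite{fiammengo} improved the bound to $3\lceil(n+2)/4\rceil$. In all these results the degree grows with the dimension. Very general hypersurfaces of degree at least four are now known to be stably irrational in all dimensions if $p\neq2$ \cite{hotchkiss,bbpz}, but stable irrationality does not exclude fibrations.

Several of our tools are adapted from earlier work. Lemma~\ref{lemma:vir} and Proposition~\ref{prop:module} are forms of Givental's polynomiality argument \cite{givental-1996,cfk}, and Lemma~\ref{lemma:contact} is the change of variables of motivic integration \cite{denef-loeser}. That Adams operations govern quantum $K$-theory at roots of unity is due to Givental and Tonita \cite{givental-tonita}; for quasimaps to symplectic quotients, statements close to Proposition~\ref{prop:adams} are in \cite{koroteev-smirnov,bai-lee}. Section~\ref{sect:dilog} is modelled on Givental's explicit reconstruction \cite{givental-viii} and on the admissible series of Kontsevich and Soibelman \cite{kontsevich-soibelman}. We prove the versions that we need.

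\section{The contact schemes of a birational model}

Let $E_i$ be the exceptional prime divisors of $\nu\colon W\to X$, and write $K_W=\nu^*K_X+\sum a_iE_i$. The group $\operatorname{Cl}W$ is freely generated by $\nu^*\Oo(1)$ and the $E_i$. So the class of a curve is a vector $\gamma=(\beta,k)$, with $k=(k_i)$.

Embed $W$ by a divisor $\nu^*\Oo(m_1)-\sum b_iE_i$. The map $X\dashrightarrow W$ is given by a vector $A$ of forms of degree $m_1$; then $W$ is the blow-up of their ideal, and all $b_i>0$. Embed $V$ by $\Oo(1)$ times a high power of a very ample bundle on $Y$. This gives in the same way a vector $A'$ of forms of degree $m_2$ and multiplicities $b'_i\geq0$. We take the power so high that $m_2\geq D$ and that all curves not contained in a fibre have degree greater than $D$. Put
$$\deg_W\gamma=m_1\beta-\sum b_ik_i,\quad \deg_V\gamma=m_2\beta-\sum b'_ik_i,\quad \omega(\gamma)=\sum a_ik_i-(N-d)\beta.$$

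Let $\gamma_0=(\beta_0,k^0)$ minimize $\beta+\deg_W\gamma$ among the classes of the minimal families. We have $\deg_V\gamma_0=D$, and $\omega(\gamma_0)=-\delta$ by freeness. Fix an integer $m$ greater than $d\beta_0$ and than all the $b'_i$.

For monic polynomials $g_i$ of degrees $k_i\geq0$ put $g=\prod g_i^{b_i}$, $g'=\prod g_i^{b'_i}$ and $L=\deg g^m$. Let $J_k$ be the affine space of the $g_i$ together with an element $x\in(\Bbbk[t]/g^m)^N$. Its coordinates are the $x_j$, $0\leq j<L$, and the coefficients $g_{ij}$ of $t^{k_i-j}$ in $g_i$.

\begin{defi}
A \emph{contact} is a point of $J_k$ such that
\begin{itemize}
\item[(a)] $f(x)=0$ and $g$ divides $A(x)$;
\item[(b)] neither $x$ nor $A(x)/g$ vanishes at a root of $g$, and $\tilde x=[A(x)/g]$ maps the scheme $g=0$ into the smooth locus of $W$;
\item[(c)] $\tilde x$ maps the scheme $g_i=0$ into $E_i$.
\end{itemize}
We denote by $S_k$ the closure of the scheme of contacts. Note that $g'$ divides $A'(x)$ on $S_k$.
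\end{defi}

\begin{lemma}\label{lemma:contact}
The scheme of contacts is smooth of codimension $L+\sum(1+a_i)k_i$. Every point of $S_k$ which satisfies {\rm(b)} is a contact.
\end{lemma}

\begin{proof}
Conditions (a) and (c) are closed, which gives the second claim. As $C\setminus\{0\}$ is smooth, a contact over any ring extends to a solution of $f(x)=0$ in the $g$-adic completion. The conditions say exactly that any such extension lifts to a map $\tilde x$ into the smooth locus of $W$, with $\tilde x^*E_i=\operatorname{div}g_i$. Deformations of $\tilde x$ are unobstructed, and they determine those of the $g_i$ by Weierstrass preparation. This proves smoothness. The tangent space is the image in $x^*T_C/g^m$ of the vector fields which lift to $W$. It has dimension $(N-1)L-\sum a_ik_i$, because the Jacobian of $\nu$ has divisor $\sum a_iE_i$.
\end{proof}

The description by $\tilde x$ does not depend on the coordinate $t$. So contacts make sense for divisors $D_i$ on any smooth curve, with $x$ a vector of sections of a line bundle over $\Theta=m\sum b_iD_i$. If the divisors split into parts with disjoint supports, the scheme of contacts is \'etale locally a product, and so is its closure.

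\medskip
From now on $e$ and $\eps$ are powers of $\ell$. Let $\mu_e$ act on a smooth variety, and let $Z$ be an invariant closed subscheme. The normal bundle of the fixed locus is the sum of its isotypic parts. For $0\neq c\in\ZZ/e$ we let a new group $\Gm$ rescale the normal coordinates of character $c$ with weight $u_c$, and we put $u_0=1$.

\begin{defi}
Put $Z^{[1]}=Z$. For $e>1$ take the normal cone of $Z^{[e/\ell]}$ along its $\mu_e$-fixed subscheme, and then its flat limits under the $e-1$ rescalings, one after another. The resulting subscheme of the normal bundle is $Z^{[e]}$.
\end{defi}

The scheme $Z^{[e]}$ lies over the fixed subscheme of $Z$. The construction commutes with products and with equivariant \'etale maps, and it respects any commuting group action. In a linear representation each step is the passage to an initial ideal, so it preserves Hilbert series.

Given $\gamma=(\beta,k)$ with $\beta\in\ZZ$, let $\mu_e$ act on $J_k$ with character $j-\beta$ on $x_j$ and $-j$ on $g_{ij}$. Give these coordinates the weights $\Ll q^{j-\beta}u_{j-\beta}$ and $q^{-j}u_{-j}$, where $\Ll$ is now an indeterminate. Let $K^e_\gamma$ be the $K$-polynomial of $S_k^{[e]}$, and put
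$$H^e_\gamma=K^e_\gamma\,\frac{(\Ll^d)_{d\beta-L}}{(\Ll)^N_\beta\prod_i(1)_{k_i}},\qquad\text{where }(a)_l=\prod_{j=1}^l(1-aq^{-j}u_{-j}).$$
This is a rational function of $\Ll$, $\sigma=q^e$ and $v_c=q^cu_c$ for $0<c<e$; we put $v_0=1$. By Lemma~\ref{lemma:contact}, it has order at least $\omega(\gamma)$ at the point where all these variables equal $1$. By construction, $H^{e\eps}_\gamma$ becomes $H^e_\gamma$ under the substitution
\begin{equation}\label{eq:subst}
\sigma\mapsto\sigma^\eps,\qquad v_{c+ej}\mapsto v_c\sigma^j\qquad(0\leq c<e,\ 0\leq j<\eps).
\end{equation}

For a vector $\rho$ with entries in $[0,e)$ we form the series
$$\Phi^e_\rho=\sum_{\gamma=(\beta,k)}H^e_{\rho+e\gamma}\,Q^\beta y^k,$$
and we write $\Phi^\circ$ for $\Phi^e_0$ at $y=0$. The operators $T$ and $T_i$ multiply $Q^\beta y^k$ by $\Ll\sigma^{-\beta}$ and by $\sigma^{k_i}$ respectively.

\begin{lemma}\label{lemma:hyper}
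{\rm(a)} The series $\Phi^\circ$ is killed by an operator $\Delta=(1-T)^{n+1}-Q\,P_0$ with $P_0\in\ZZ[\sigma^{\pm1},T^{\pm1}][[v]]$.\\
{\rm(b)} The coefficient of each monomial $y^k$ in $\Phi^e_\rho$ is $P\Phi^\circ$, where $P$ lies in $\QQ[\sigma^{\pm1},T^{\pm1}][[v]][Q]$ up to a denominator in $\ZZ[\sigma]$.
\end{lemma}

\begin{proof}
The factors of $(a)_l$ which contain some $v_c$ are units in the ring of power series in $v$. Up to such a unit, the ratio of two consecutive coefficients of $\Phi^\circ$ is $\prod_{0\leq i<d}(1-T^d\sigma^i)/(1-T)^N$. This gives (a).

Let $s$ be the first entry of $\rho$. We have $H^e_{(s+eb,k)}(\Ll)=H^e_{(s,k)}(\Ll\sigma^{-b})H^e_{(eb,0)}(\Ll)$, so the coefficients in (b) have the form $H^e_{(s,k)}(T)\Phi^\circ$. In the same way $Q^b\Phi^\circ=H^e_{(-eb,0)}(T)\Phi^\circ$, and $H^e_{(-eb,0)}$ is $r_b$ times a unit. Restrict the class of $S_k^{[e]}$ to the subspace where $g_i=t^{k_i}$ and $x=t^sx'(t^e)$. We get a polynomial in $v$ whose coefficients are classes on $J(\lceil(L-s)/e\rceil,\lceil(L-ds)/e\rceil)$, and Lemma~\ref{lemma:span} gives (b).
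\end{proof}

In particular $\Phi^e_\rho$ is regular at $\Ll=1$, and modulo $(1-\Ll)^{n+1}$ it has no negative powers of $Q$. We denote this reduction by $I^e_\rho$, and we put $I^e=I^e_0$. Since $I^e$ has constant term $1$, every series with values in $\QQ(\sigma,v)[\Ll]/(1-\Ll)^{n+1}$ has unique \emph{coordinates} in the basis $I^e,TI^e,\dots,T^nI^e$.

\section{Getting relations from polynomiality}

Let $R_e$ be the ring obtained from $\Zl[\sigma^{\pm1},v]$ by inverting all the $1-v_c\sigma^j$ with $0<c<e$.

\begin{prop}\label{prop:module}
For every Laurent monomial $\mm$ in $T$ and the $T_i$, the coordinates of $\mm I^e_\rho$ lie in $R_e[[Q,y]]$.
\end{prop}

\begin{proof}
Let $\rho=(s,(s_i))$ and $(\beta,k)\equiv\rho\bmod e$. Over the space $\prod\PP^{k_i}$ of divisors $D_i$ on $\PP^1$ consider the bundle $H^0(\Theta,\Oo(\beta))^N$, and let $Z$ be the closure of the contacts in it. Let $\mu_e$ act by rotation, in such a way that the section $t^s$ is invariant. We take the fixed component on which $x=t^sx'(t^e)$ and $D_i-s_i\cdot0$ is pulled back from $\PP^1/\mu_e$. It is a bundle over a product $B$ of projective spaces.

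The restriction $\alpha$ of the class of $Z^{[e]}$ to this component is a polynomial in $v$. It satisfies the hypotheses of Lemma~\ref{lemma:vir} on the line $\PP^1/\mu_e$, with
$$c=\lceil(L_\rho-s)/e\rceil-\lceil(L_\rho-ds)/e\rceil,\qquad L_\rho=m\sum b_is_i.$$
We multiply $\alpha^{\rm vir}$ by
\begin{equation}\label{eq:moving}
\lambda_{-1}(\mathcal N_1^*)\big/\lambda_{-1}(\mathcal N_2^*)\,\lambda_{-1}(\mathcal N_3^*).
\end{equation}
Here $\mathcal N_1$ and $\mathcal N_2$ are the non-invariant parts of $R\Gamma(\Oo(d\beta)(-\Theta))\otimes\Oo_\Qq(d)$ and of $H^0(\Oo(\beta))^N\otimes\Oo_\Qq(1)$, and $\mathcal N_3$ is the normal bundle of $B$. The isotypic parts carry the weights $u_c$, so that \eqref{eq:moving} is a power series in $v$.

At a fixed point, \eqref{eq:moving} is the product of a factor from $0$ and a factor from $\infty$. The first supplies exactly the factors of $H^e_\gamma/K^e_\gamma$ which contain some $v_c$. So by Lemma~\ref{lemma:vir} the generating series of the Euler characteristics is $\chi(X,I^e_\rho I')$. The series $I'$ comes from $\infty$, does not depend on $\rho$, and has constant term $1$.

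Let $I'_j$ be obtained from $I'$ by multiplying the coefficient of $Q^b$ by $(\Ll\sigma^b)^j$. Twisting by powers of the tautological bundles of $\Qq$ and $B$, we see that the coefficients of $\chi(X,\mm I^e_\rho\cdot I'_j)$ are Euler characteristics as well, up to powers of $\sigma$. Hence they lie in $\ZZ[\sigma^{\pm1}][[v]]$. The coordinates $z_i$ of $\mm I^e_\rho$ solve the system
\begin{equation}\label{eq:system}
\chi(X,\mm I^e_\rho\cdot I'_j)=\sum_{i=0}^nz_i\,\chi(X,T^iI^e\cdot I'_j),\qquad 0\leq j\leq n.
\end{equation}
At $Q=y=0$ its determinant is $\det\chi(X,\Ll^{i+j})=\pm d^{n+1}$, which is prime to $\ell$. So the coefficients of the $z_i$ lie in $\Zl[\sigma^{\pm1}][[v]]$. They are also rational functions whose denominators are products of factors $1-\sigma^j$ and $1-v_c\sigma^j$. Therefore they lie in $R_e$.
\end{proof}

Let $O$ be the localization of $\ZZ[\sigma]$ at $(\ell,\sigma-1)$. Let $\Dd$ be the ring of operators which are power series in $v,Q,y$ with coefficients in $O[T^{\pm1},T_i^{\pm1}]$. For $P\in\Dd$ we define $\Psi^\eps P$ by putting $\sigma=1$ and raising all the other variables to the power $\eps$. If $\zeta\in\CC$ is a primitive $\eps$-th root of unity, $\Psi^\eps$ is a ring homomorphism from $\Dd|_{\sigma=1}$ to the centre of $\Dd|_{\sigma=\zeta}$.

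\begin{prop}\label{prop:adams}
If $P\in\Dd$ kills $I^e$, then the coordinates of $(\Psi^\eps P)I^e$ vanish at $\sigma=\zeta$.
\end{prop}

\begin{proof}
\emph{Step 1: a split series.} As $\ell\neq p$, we can let $\mu_e$ permute cyclically the factors of the product $S_k^{\times e}\subset J_k^{\times e}$. In the isotypic part of character $c$, give $x_j$ and $g_{ij}$ the weights $\Ll\sigma^{j-\beta}v_c$ and $\sigma^{-j}v_c$. Let $\tilde K^e_\gamma$ be the $K$-polynomial of $(S_k^{\times e})^{[e]}$, and put
$$\tilde I^e=\sum_{\beta\geq0,\,k}\tilde K^e_\gamma\prod_{c=0}^{e-1}\frac{\langle\Ll^dv_c\rangle_{d\beta-L}}{\langle\Ll v_c\rangle^N_\beta\prod_i\langle v_c\rangle_{k_i}}\;Q^\beta y^k \mod(1-\Ll)^{n+1}.$$
A generator of $\mu_{e\eps}$ permutes cyclically the $\eps$ factors of $(S_k^{\times e\eps})^{[e]}=((S_k^{\times e})^{[e]})^{\times\eps}$. The trace of an operator which permutes cyclically the factors of a tensor power is the trace of its $\eps$-th power on one factor. The later steps of the degeneration preserve these traces. Therefore
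\begin{equation}\label{eq:split}
\tilde I^{e\eps}\big|_{v_{c+ej}=v_c\zeta^j}=\tilde I^e(\Ll^\eps,\sigma^\eps,v^\eps,Q,y).
\end{equation}

\emph{Step 2: a pencil of curves.} We claim that the coordinates of $\mm\tilde I^e$ in the basis $T^i\tilde I^e$ lie in $R_e[[Q,y]]$, and that at $\sigma=1$ they agree with those of $\mm I^e$.

Consider the curves $\Sigma_\lambda=\{z_0^e-z_1^e=\lambda z_2\}$ in $\PP(1,1,e)$, $\lambda\in\mathbb A^1$, with $\mu_e$ acting on $z_0$. The quotient is the line with coordinate $z_2/z_1^e$, and the direct image of $\Oo_{\Sigma_\lambda}$ on it is $\Oo\oplus\Oo(-1)^{e-1}$. The curve $\Sigma_1$ is $\PP^1$ with its rotation, while $\Sigma_0$ consists of $e$ lines through the vertex. The group $\Gm$ acts on the family by rescaling $z_2$ and $\lambda$ in opposite ways.

Repeat the construction of Proposition~\ref{prop:module}, with $\rho=0$, on this family. The $D_i$ are now Cartier divisors in the linear systems $|\Oo(k_i)|$, where $e\mid k_i$, and $Z$ is the closure of the contacts over $\lambda\neq0$. As $H^1(\Oo_{\Sigma_\lambda})=0$, these systems are open in the scheme of effective Cartier divisors. So near a $\Gm$-fixed divisor on $\Sigma_0$, the scheme $Z$ is \'etale locally a product. One factor comes from the vertex and includes $\lambda$. The other comes from the $e$ points with $z_2=0$, and is a product of $e$ copies of some $S_{k'}$, permuted cyclically.

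Lemma~\ref{lemma:vir} thus shows that for $\lambda=0$ the Euler characteristics are the coefficients of $\chi(X,\mm\tilde I^e\cdot\tilde I'_j)$, where $\tilde I'$ comes from the vertex and has constant term $1$. We obtain a system like \eqref{eq:system}, which gives the first claim. At $\sigma=1$ the two systems coincide, because the Euler characteristics do not depend on $\lambda$. This gives the second claim.

\emph{Step 3.} By linearity we may take $P=\mm-\sum z_iT^i$, where the $z_i$ are the coordinates of $\mm I^e$. Let $I''$ be obtained from $I^{e\eps}$ by the substitution \eqref{eq:subst} together with $Q\mapsto Q^\eps$, $y\mapsto y^\eps$. Let $\mathbb M$ be the free module over $\CC[[\sigma-\zeta,v,Q,y]]$ with basis $T^iI''$, $0\leq i\leq n$. By Proposition~\ref{prop:module} for $e\eps$, it is stable under $T$ and the $T_i$, and it contains $I^e$. The $T^iI^e$ also form a basis of $\mathbb M$, since they agree with the $T^iI''$ modulo $Q,y$.

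Using Step 2 for $e$, then \eqref{eq:split}, then Step 2 for $e\eps$, we find that $(\Psi^\eps P)I''\in(\sigma-\zeta)\mathbb M$. As $\Psi^\eps P$ is central at $\sigma=\zeta$, it kills the whole of $\mathbb M/(\sigma-\zeta)\mathbb M$.
\end{proof}

\section{Quantum dilogarithms and a congruence}\label{sect:dilog}

Let $\Dd_0\subset\Dd$ consist of the operators which do not involve the $T_i$. For $r\in O$ and a monomial $\mm=(-1)^{a\beta}v^\alpha Q^\beta y^kT^a$ with $k\neq0$, we call \emph{quantum dilogarithm} the operator
$$\Ee=\exp\sum_{i\geq1}\frac{r(\sigma^i)\,\mm^i}{i\,(1-\sigma^i)}.$$
If $\nn$ is a monomial with $\nn\mm=\sigma^h\mm\nn$, then
$$\Ee\,\nn\,\Ee^{-1}=\exp\Big(\sum_{i\geq1}r(\sigma^i)\,\frac{1-\sigma^{hi}}{1-\sigma^i}\,\frac{\mm^i}{i}\Big)\,\nn.$$
The exponential has coefficients in $O$ by Dwork's lemma, because $\sigma\mapsto\sigma^\ell$ lifts the Frobenius of $O/\ell$. So conjugation by $\Ee^{\pm1}$ preserves $\Dd$, $\Dd_0$ and $Q^{-1}\Dd_0$.

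This conjugation also commutes with $\Psi^\eps$. Indeed, at $\sigma=1$ the exponential is $(1-\mm)^{-hr(1)}$. The exponential attached to $\nn^\eps$ is $(1-\mm^\eps)^{-hr(1)}$ at $\sigma=\zeta$, and our sign makes $\mm^\eps=\Psi^\eps\mm$ there.

\begin{prop}\label{prop:dilog}
Let $I^\circ=I^e|_{y=0}$. There is a $y$-adically convergent product $\Uu$ of quantum dilogarithms such that $I^e=\Uu I^\circ$.
\end{prop}

\begin{proof}
Suppose that we have found $\Uu$ such that
$$I^e-\Uu I^\circ=\sum_{|k|=K}\sum_{j=0}^nz_{kj}\,y^k\,T^jI^\circ+O(y^{K+1}),\qquad z_{kj}\in\QQ(\sigma)[[v,Q]].$$
It is enough to prove that $(1-\sigma)z_{kj}\in O[[v,Q]]$. For then we can remove these terms by multiplying $\Uu$ on the right by a $(v,Q)$-adically convergent product of quantum dilogarithms.

Fix $k$ and choose $i$ with $k_i>0$. The operator $P_\eps=T_i^\eps\Uu T_i^{-\eps}\Uu^{-1}$ lies in $1+(y)\Dd_0$, and $T_i^\eps-P_\eps$ kills $\Uu I^\circ$. So the coordinates of $(T_i^\eps-P_\eps)I^e$ are $O(y^K)$, and their coefficients of $y^k$ are $(\sigma^{\eps k_i}-1)z_{kj}$.

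For $\eps=1$, Proposition~\ref{prop:module} gives $(\sigma^{k_i}-1)z_{kj}\in O[[v,Q]]$. It also gives $P'\in(y)^K\Dd_0$ such that $T_i-P_1-P'$ kills $I^e$. Now let $\eps>1$. At $\sigma=\zeta$ we have $\Psi^\eps P_1=P_\eps$, while $\Psi^\eps P'=O(y^{\eps K})$. By Proposition~\ref{prop:adams}, $(\sigma^{\eps k_i}-1)z_{kj}$ vanishes at $\zeta$, so $z_{kj}$ has no pole there. Up to a unit of $O$, the polynomial $\sigma^{k_i}-1$ is a product of cyclotomic polynomials of $\ell$-power order. Hence only the factor $\sigma-1$ can remain in the denominator.
\end{proof}

Let $\tau^d=\sigma$. From now on $\tau_0$ is a primitive $\ell$-th root of unity and $\zeta=\tau_0^d$. For $j=1,\ell$ put
$$F^e_j=\sum_\gamma H^e_\gamma\big|_{\Ll=\tau^j}\,Q^\beta y^k.$$
No denominator vanishes, since $d\nmid j$, and the terms with $d\beta-L\geq ej$ are zero. For any series $F$, let $F_\gamma$ be its coefficients and let $[F]_e$ be the sum of its terms with $\gamma$ divisible by $e$. As $j<d$, we have $[F^e_j]_e=1+O(Q^{-1})$ at $y=0$. So we can expand $F^e_j/[F^e_j]_e$ in powers of $y$ and $Q^{-1}$, and the coefficients are rational functions of $\tau$ and $v$.

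\begin{prop}\label{prop:values}
{\rm(a)} The series $F^e_1/[F^e_1]_e$ is regular at $\tau=1$. Its value $\Xi^e$ is a power series in $Q,y$ with coefficients in $\Zl[v,(1-v_c)^{-1}]$. If the entries of $\gamma$ lie in $[0,e)$, then $\Xi^e_\gamma$ is the value at $\sigma=1$ of $H^e_\gamma|_{\Ll=1}$.\\
{\rm(b)} The series $F^e_\ell/[F^e_\ell]_e$ is regular at $\tau=\tau_0$. Its value is congruent to $\Xi^e$ modulo $1-\zeta$ in $\Zl[\zeta][[v,Q,y]]$.\\
{\rm(c)} The series $TF^1_\ell/F^1_\ell$ and $T_iF^1_\ell/F^1_\ell$ are regular at $\tau_0$, with values in $\Zl[\zeta][[Q,y]]$.
\end{prop}

\begin{proof}
Let $(j,\tau_*)$ be $(1,1)$ or $(\ell,\tau_0)$, and put $\Ll=\tau^j$ throughout. Then $\Phi^\circ=1+\sum_{b\geq1}c_bQ^{-b}$, where up to a unit
$$c_b=\prod_{0\leq i<b}(1-\tau^{j+di})^N\Big/\prod_{0\leq i<db}(1-\sigma^{j+i}).$$
The order of $c_b$ at $\tau_*$ is $(N-d)b$ in the first case and $N\lceil b/\ell\rceil-\lceil db/\ell\rceil$ in the second. In both cases it is positive and tends to infinity.

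We work with power series in $y$ over the ring of those series $\sum_{\beta\in\ZZ}a_\beta Q^\beta$, $a_\beta\in\CC[[v]]((\tau-\tau_*))$, whose orders are bounded below and tend to infinity as $\beta\to-\infty$. On these series $\Dd_0[1/(\tau-\tau_*)]$ and $\Uu$ act. Modulo left multiples of the operator $\Delta$ of Lemma~\ref{lemma:hyper}(a), any operator reduces $Q$-adically to one of degree at most $n$ in $T$. So an operator which kills $I^\circ$ is a left multiple of $\Delta$, and it kills $\Phi^\circ$. By Propositions~\ref{prop:module} and~\ref{prop:dilog} we have $I^e_\rho=P_\rho\Uu I^\circ$ with $P_\rho\in\Dd_0$, and $P_\rho=1$ for $\rho=0$. Lemma~\ref{lemma:hyper}(b) now gives
$$\Phi^e_\rho=P_\rho\,\Uu\,\Phi^\circ.$$

Put $\Omega=\Uu\cdot1$, and let $O'$ be the localization of $\ZZ[\tau]$ at $(\ell,\tau-1)$. We claim that $P\Omega/\Omega\in O'[[v,Q,y]]$ for all $P\in\Dd_0$. The identity $\Uu T\Uu^{-1}\Omega=\tau^j\Omega$ can be written as
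$$T\Omega=\tau^j(1+P'')\Omega,\qquad P''\in(y)\Dd_0.$$
If $T\Omega/\Omega$ is integral modulo $y^K$, then so are all the $T^i\Omega/\Omega$, which are products of its shifts or of their inverses. The identity then shows that $T\Omega/\Omega$ is integral modulo $y^{K+1}$, and the claim follows. The same recursion shows that the value of $P\Omega/\Omega$ at $\tau=1$ does not depend on $j$.

Now
$$\Phi^e_\rho/\Omega=P_\rho\Omega/\Omega+\sum_{b\geq1}c_b\,(P_\rho\,\Uu Q^{-b}\Uu^{-1})\Omega/\Omega,$$
and the sum vanishes at $\tau_*$. So $\Phi^e_\rho/\Phi^e_0$ is regular at $\tau_*$, with the same value as $P_\rho\Omega/\Omega$. The values of an element of $O'$ at $1$ and at $\tau_0$ are congruent modulo $1-\zeta$. Summing over $\rho$ we get (b) and the first two assertions of (a); the possible denominators are visible in $H^e_\gamma$. At $\tau=1$ the constant term of $P_\rho\Omega/\Omega$ is that of $P_\rho$ at $T=1$, which gives the last assertion of (a). For (c), replace $P_\rho$ by $T$ or by $T_i\Uu T_i^{-1}\Uu^{-1}$.
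\end{proof}

Put $\theta_c=1-v_c$, so that $\theta_0=0$. Since $H^e_\gamma$ has order at least $\omega(\gamma)$ and $\omega$ is additive, $\Xi^e_\gamma$ is a Laurent polynomial in the $\theta_c$ whose terms have degree at least $\omega(\gamma)$. Let $\bar\Xi^e_\gamma$ be its part of degree $\omega(\gamma)$, reduced modulo $\ell$.

Let $\operatorname{val}$ be the Gauss valuation of $\QQ(\zeta)(\theta)$ for which $1-\zeta$ and the $\theta_c$ have value $1$. On $\Zl[\zeta][\theta]$ its graded ring is $\FF_\ell[z,\theta]$, where $z$ is the class of $1-\zeta$. Let $\Upsilon^e$ be obtained from $\Xi^{\ell e}$ by putting $v_{c+ej}=v_c\zeta^j$. Then $\operatorname{val}\Upsilon^e_\gamma\geq\omega(\gamma)$. The forms of degree $\omega(\gamma)$ make up a series $\bar\Upsilon^e$, which is obtained from $\bar\Xi^{\ell e}$ by the substitution
\begin{equation}\label{eq:linear}
\theta_{c+ej}\mapsto\theta_c+jz.
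\end{equation}

\begin{prop}\label{prop:descent}
The series $\bar\Upsilon^e/[\bar\Upsilon^e]_e$ is regular at $z=0$, and its value is $\bar\Xi^e$.
\end{prop}

\begin{proof}
The substitution \eqref{eq:subst} with $\eps=\ell$, together with $\tau\mapsto\tau^\ell$, turns $F^{\ell e}_1$ into $F^e_\ell$. Dividing numerator and denominator by the image of $[F^{\ell e}_1]_{\ell e}$, we see that the value of $F^e_\ell/[F^e_\ell]_e$ at $\tau_0$ is $\Upsilon^e/[\Upsilon^e]_e$. By Proposition~\ref{prop:values}(b), each coefficient of this series differs from that of $\Xi^e$ by $(1-\zeta)a/b$. Here $a\in\Zl[\zeta][\theta]$, and $b$ is a product of factors $1-v_c\zeta^j$ with $c\neq0$. The initial form of the difference is $z\bar a/\prod(\theta_c+jz)$, which vanishes at $z=0$.
\end{proof}

\section{Proofs of the main results}

We write $G^e_\gamma=H^e_\gamma|_{\Ll=1}$, and $\gamma\leq\gamma_0$ means that all the entries of $\gamma$ lie between $0$ and those of $\gamma_0$. The geometric facts about $G^e_\gamma$ are proved in the lemmas at the end of the section.

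\begin{proof}[Proof of Proposition~\ref{prop:main}]
Suppose that $\gamma_0$ is not divisible by $\ell$. We disregard all exponents except those $\gamma\leq\gamma_0$. By Lemma~\ref{lemma:count}(b), the function $G^e_{\gamma_0}$ has a well defined form $\bar G^e$ of degree $-\delta$ modulo $\ell$, in the variables $\theta_c$ and $z=1-\sigma$. None of its denominators is killed by \eqref{eq:linear}. So \eqref{eq:subst} shows that \eqref{eq:linear} turns $\bar G^{\ell e}|_{z=0}$ into $\bar G^e$.

We claim that for all $e\geq\ell$
$$\bar\Xi^e=1+(\text{terms with }\deg_V\gamma\geq D),\qquad\bar\Xi^e_{\gamma_0}=\bar G^e|_{z=0}.$$
For large $e$ this follows from Proposition~\ref{prop:values}(a) and Lemma~\ref{lemma:vanish}. If the claim holds for $\ell e$, then $\bar\Upsilon^e$ has the same shape, and $\bar\Upsilon^e_{\gamma_0}=\bar G^e$. As $\deg_V\gamma_0=D$, the exponent $\gamma_0$ is not a sum of two exponents with $\deg_V\gamma\geq D$. For $e\geq\ell$ it does not occur in $[\bar\Upsilon^e]_e$ either. So Proposition~\ref{prop:descent} gives the claim for $e$.

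Therefore $\bar\Upsilon^1$ has the same shape too, and $\bar\Upsilon^1_{\gamma_0}=\bar G^1=\pm\mu z^{-\delta}$ by Lemma~\ref{lemma:count}(a). Suppose that $\ell\nmid k^0_i$. The value of $T_iF^1_\ell/F^1_\ell-1$ at $\tau_0$ is
$$\frac1{\Upsilon^1}\sum_\gamma(\zeta^{k_i}-1)\,\Upsilon^1_\gamma\,Q^\beta y^k.$$
Its coefficient at $\gamma_0$ has valuation at least $1-\delta$, and its form of degree $1-\delta$ is $\pm k^0_i\mu z^{1-\delta}$. This coefficient is integral by Proposition~\ref{prop:values}(c), and $\delta\geq2$. Hence $\mu\equiv0\bmod\ell$. If $\ell$ divides all the $k^0_i$, then $\ell\nmid\beta_0$, and we argue in the same way with $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:p}]
Suppose that $X$ is birational to a conic bundle $V\subset\PP^2\times Y$, and let $W$ be the normalization of the graph. The map $W\to V$ is an isomorphism on the generic fibre. At a general point there is only one minimal family, and it is free. Its closure is the image of the plane of the maps $t\mapsto b/(t-a)$ under a finite birational map, and $a,b$ have weight one. So $\mu=1$.

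By Proposition~\ref{prop:main}, the class of the fibre is divisible by every prime $\ell<d$ with $\ell\nmid d$ and $\ell\neq p$. If $X$ is ruled, we can choose $V$ with a rational section, which has degree $1$ on the fibres; taking $\ell=2$ we get (i). In general $K_W$ has degree $-2$, so for (ii) we need an odd $\ell$. For $d=4,5,6$ take $\ell=3,3,5$. For $d\geq7$ there are two odd primes less than $d$ which do not divide $d$, and one of them differs from $p$. This is clear if $d$ is prime or $d\leq10$; otherwise there are two primes between $d/2$ and $d$ \cite{ramanujan}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fib}]
Suppose that such a map exists and that $d>\kappa+1$. As $X$ is uniruled, $n\geq d-1>\kappa$. By the relative minimal model program \cite[Corollary 1.3.3]{bchm}, $X$ is birational to a Mori fibre space whose general fibre $V_0$ is a terminal Fano variety of dimension at most $\kappa$. Its base $Y'$ has positive dimension.

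Terminal Fano varieties of bounded dimension form a bounded family \cite{birkar}. So for some $j=j(\kappa)$ the divisor $-jK_{V_0}$ embeds $V_0$ in a space $\PP^{n'}$ of bounded dimension, with equations of bounded degree. This gives a model $V\subset\PP^{n'}\times Y'$, and we take $W$ smooth. At a general point all the minimal families are free, since $p=0$ \cite[II.3]{kollar-book}. Moreover $D\leq2\kappa j$ by \cite{miyaoka-mori}.

The closures of the minimal families are thus components of a cone whose ambient dimension, weights and degrees of equations are bounded in terms of $\kappa$. By B\'ezout's theorem, $\delta$ and the positive rational number $\mu$ take only finitely many values. Since $\delta=-K_W\cdot\gamma_0$, Proposition~\ref{prop:main} gives $\delta\mu\in\ell\Zl$ for a prime $\ell$ with $d/2<\ell<d$. This is impossible for large $d$.

Now let $\kappa=2$ and $d\geq8$. There is a prime $\ell<d$ which does not divide $d$ and differs from $2,3,5,19,23$. Indeed one of $7,11,13$ will do unless $1001\mid d$, and in that case we take $\ell>d/2$. If $V_0$ is $\PP^1$ or $\PP^2$, then $\mu=1$ and $\delta\leq3$, a contradiction.

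Otherwise $V_0$ is a del Pezzo surface of degree at most $8$. The minimal families correspond to the rational curves of anticanonical degree $2$ through a general point, and each has $\delta=2$ and multiplicity $1$. These curves avoid any given subset of codimension two, and the relative Picard number is one, so they all have the same class on $W$. Every stable map of anticanonical degree $2$ through a general point is irreducible and free. Hence $\mu$ is the sum of the corresponding Gromov--Witten invariants, which are known from the associativity equations \cite{gottsche-pandharipande}. For $K_{V_0}^2=1,\dots,6$ it equals
$$2160+240\cdot12+90=5130,\quad126+12=138,\quad27,\quad10,\quad5,\quad3,$$
and in the other cases it is at most $2$. None of these numbers is divisible by $\ell$.
\end{proof}

Let $\xi\in C\setminus\{0\}$ represent the point fixed in the Introduction.

\begin{lemma}\label{lemma:bubble}
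Consider a point of $S_k$ with $x=\xi s(t)$, where $s$ is monic of degree at most $\beta_0$. Then $A'(x)/g'$ vanishes to order at least $D$ at every root of $sg$.
\end{lemma}

\begin{proof}
At a root of $s$ which is not a root of $g$ the order is at least $m_2\geq D$. So consider a root of $g$. Our point is the specialization of a contact defined over a complete discretely valued field. After a finite extension and a translation, we may assume that the root is $0$ and that $g(0)=0$ for the contact too. Write $x=\sum x_jt^j$ for the contact, and let $\beta$ be the order of $s$ at $0$.

The vector $x_0$ is nonzero and $A(x_0)=0$, so its direction does not reduce to $[\xi]$. The direction of $x_\beta$ does. Hence the Newton polygon of the norms $|x_0|,\dots,|x_\beta|$ has an edge for which the direction at the right end reduces to $[\xi]$ and the direction at the left end does not. After a further extension, choose $\varpi$ with $|\varpi|<1$ such that the terms of $x(\varpi t)$ of largest norm are those on this edge. The normalized reduction $\bar x$ of $x(\varpi t)$ is a nonconstant map which sends $\infty$ to $[\xi]$. For the Gauss norm we have
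$$|f(x(\varpi t))|\leq|g(\varpi t)|^m\leq|\varpi|^m<|\varpi|^{d\beta}\leq|x(\varpi t)|^d,$$
so $\bar x$ is a rational curve on $X$. The normalized reduction of $(A'(x)/g')(\varpi t)$ parametrizes the image of this curve in $V$, hence has degree at least $D$. As $|\varpi|<1$, this degree is at most the order at $0$ of the reduction of $A'(x)/g'$.
\end{proof}

\begin{lemma}\label{lemma:vanish}
If $0\neq\gamma\leq\gamma_0$ and $\deg_V\gamma<D$, then $G^e_\gamma=0$.
\end{lemma}

\begin{proof}
We first give a formula which holds for every $\gamma\leq\gamma_0$ with $k\neq0$. Here $L\geq m>d\beta$. Let $M\subset J_k$ be defined by the coefficients of $t^j$, $d\beta\leq j<L$, in the remainder of $f(x)$ modulo $g^m$. It contains $S_k$. Let $o$ be the point $g_i=t^{k_i}$, $x=\xi t^\beta$. As $df(\xi)\neq0$, the equations have independent differentials at $o$, so $M$ and $M^{[e]}$ are smooth there. The same is true when $\xi$ is replaced by any point of $C\setminus\{0\}$.

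Let $\chi^e$ be the restriction to $o$ of the class of $S_k^{[e]}$ in $M^{[e]}$; it is a Laurent polynomial in $q$ and the $u_c$. Restricting to the locus $(\mathbb A^N\setminus\{0\})t^\beta$ we find
$$K^e_\gamma\equiv\chi^e\prod_{0\leq j<L-d\beta}(1-\Ll^dq^ju_j)\mod(1-\Ll)^2,$$
and therefore
\begin{equation}\label{eq:rank}
G^e_\gamma=\chi^e\Big/\Big((1)^N_\beta\prod_i(1)_{k_i}\Big).
\end{equation}
Under the hypotheses of the lemma $k\neq0$, because $m_2\geq D$. By Lemma~\ref{lemma:bubble} we have $o\notin S_k$, so $\chi^e=0$.
\end{proof}

\begin{lemma}\label{lemma:count}
{\rm(a)} The value of $(1-q^{-1})^\delta G^1_{\gamma_0}$ at $q=1$ is $\mu$.\\
{\rm(b)} The function $G^e_{\gamma_0}$ is a Laurent polynomial with integer coefficients divided by a product of factors $1-q^{-j}u_{-j}$ with $\ell\nmid j$.
\end{lemma}

\begin{proof}
We have $k^0\neq0$: a curve of class $\gamma_0$ is contracted by the nonconstant map $X\dashrightarrow Y$, so it must meet the base locus. We keep the notation of the previous proof, with $\gamma=\gamma_0$. Let $U\subset M$ be the affine space where $x=\xi t^{\beta}+(\text{lower terms})$, and let $\Gamma=S_k\cap U$. The coordinates on $U$ are those of negative weight in $q$, and they give the denominator of \eqref{eq:rank}. Rotation contracts $U$ to $o$, so $M$ is smooth along $U$. Hence $G^1_{\gamma_0}$ is the alternating sum of the Hilbert series of the modules $\operatorname{Tor}^M_i(\Oo_{S_k},\Oo_U)$, which are supported on $\Gamma$.

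On $\Gamma$ the polynomial $f(x)$ vanishes, and $A'(x)/g'$ is a vector of polynomials of degree $D$. If it defines a nonconstant map, then by the minimality of $D$ it has no zeros and lies in the cone of the Introduction. If it defines a constant map, then $x=\xi s(t)$, and by Lemma~\ref{lemma:bubble} all the roots of $sg$ coincide. Such points form a set of dimension at most one. It follows that the map $A'(x)/g'$ sends only $o$ to the origin, and so it is finite. It also follows that $o$ is the only $\mu_\ell$-fixed point of $\Gamma$, since a map of least degree cannot factor through $t^\ell$.

So $\dim\Gamma\leq\delta$, and a component of dimension $\delta$ dominates a minimal family. At its generic point, $x$ and $A(x)/g$ have degrees $\beta_0$ and $\deg_W\gamma_0$. By the choice of $\gamma_0$ they have no zeros. Then Lemma~\ref{lemma:contact} shows that the point is a contact, and the family has class $\gamma_0$. Conversely, the generic member of a minimal family of class $\gamma_0$ lifts to $W$ and gives such a point. Near it, $\Gamma$ is the scheme of maps $\PP^1\to W$ which send $\infty$ to $[\xi]$. By freeness this is smooth of dimension $-\omega(\gamma_0)=\dim S_k+\dim U-\dim M$, so the intersection of $S_k$ and $U$ is transversal there. A finite birational map of cones preserves multiplicities, and (a) follows.

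For (b) we may assume $e\geq\ell$, by \eqref{eq:subst}. We claim that near $o$ all the coordinates of negative weight vanish on the $\mu_\ell$-fixed set of $S_k$. Otherwise take a component through $o$ on which one of them does not vanish, and let $R$ be its ring, graded by the weight in $q$. The map $\operatorname{Proj}\bigoplus_{i\geq0}R_{-i}\to\operatorname{Spec}R_0$ is projective and dominant, hence onto. So the component has a point where the invariant functions take the same values as at $o$, and where some coordinate of negative weight is nonzero. At that point $x_\beta=\xi$ and all the coordinates of positive weight vanish. It is thus a fixed point of $\Gamma$ different from $o$, a contradiction.

Consequently the $\mu_\ell$-invariant coordinates of negative weight are nilpotent near $o$ on $S_k^{[\ell]}$. By passing to initial forms, they are nilpotent near $o$ on $S_k^{[e]}$. They are part of a regular system of parameters of $M^{[e]}$ at $o$. So near $o$ the class of $S_k^{[e]}$ is a direct image from their zero locus, and $\chi^e$ is divisible by all the factors with $\ell\mid j$ in the denominator of \eqref{eq:rank}.
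\end{proof}

\end{document}
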